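\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathfrak B}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\nn}{\mathsf n}
\newcommand{\HH}{\mathrm H}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\half}{{\textstyle\frac12}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rk}
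\DeclareMathOperator{\len}{len}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Non-vanishing of almost all modular $L$-functions]
{Non-vanishing of almost all modular $L$-functions at the central point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Order the primitive forms with trivial character, of all weights $k$ and all levels $q$, by $\max(k,q)$. We prove unconditionally that $100\%$ of those with root number $+1$ have a non-zero central value. For almost every level it is enough to average over weights slightly beyond the largest prime factor of the level. The proof adds the prime factors to the level one at a time, by means of the $p$-adic representation theory of $\GL_2(\Q_p)$ and an archimedean bound for modular symbols.
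\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the central values of $L$-functions of primitive forms when the weight and the level both vary, with no restriction on the shape of the level.

We first fix the basic notions. For $k=2\kappa\ge2$ and $q\ge1$, let $\HH_k^*(q)$ be the set of primitive forms $f=\sum a_f(m)e(mz)$ of weight $k$ on $\Gamma_0(q)$. The function
\[
L(s,f)=\sum_{m\ge1}a_f(m)m^{-s-(k-1)/2}
\]
is entire and satisfies a functional equation under $s\mapsto1-s$, with a sign $\varepsilon_f=\pm1$. The value $L(\half,f)$ is zero when $\varepsilon_f=-1$. We write $\HH_k^+(q)$ for the set of even forms, those with $\varepsilon_f=1$, and put
\[
Z_k(q):=\big|\{f\in\HH_k^+(q):L(\half,f)=0\}\big|.
\]
The conjectures of Brumer \cite{Bru} and of Katz \& Sarnak \cite{KS} predict that these forms make up a proportion zero of the even ones.

For $q$ prime and $k=2$, Duke \cite{Du} showed that a proportion $\gg(\log q)^{-2}$ of the central values are non-zero. Kowalski \& Michel \cite{KM} and VanderKam \cite{V} obtained a positive proportion. For squarefree $q$ with $\varphi(q)\sim q$, Iwaniec \& Sarnak \cite{IS} proved
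\begin{equation}\label{IS}
Z_k(q)\le\big(\half+o(1)\big)\,|\HH_k^+(q)|\qquad(q\to\infty).
\end{equation}
Under the Riemann hypothesis for the relevant $L$-functions, Iwaniec, Luo \& Sarnak \cite{ILS} replaced $\frac12$ by $\frac7{16}$.

Rouymi \cite{R1} asked how the arithmetic of the level affects this problem, and studied the levels $p^a$ with $p$ fixed and $a\to\infty$. He obtained a harmonic proportion $\gg(\log q)^{-3}$ of non-vanishing, and later a positive proportion \cite{R2}. Balkanova \& Frolenkov \cite{BF} then reached the analogue of \eqref{IS} for these levels.

At level one, Luo \cite{Lu} obtained a positive proportion in each large weight divisible by $4$. Very recently, congruences modulo $2$ between forms of half-integral weight have given $Z_k(1)=0$. See Xue \cite[Theorem 1.2]{X}, who attributes this case to Jin and also treats the quadratic twists of level one forms by discriminants $D=o(k)$.

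Here we prove the conjectured proportion for the family of all levels.

\begin{thm}\label{t1}
Let $Q\to\infty$ and $K\ge Q^{1-o(1)}$, for instance $K=Q$. Then
\[
\sum_{q\le Q}\sum_{k\le K}Z_k(q)=o\Big(\sum_{q\le Q}\sum_{k\le K}|\HH_k^+(q)|\Big).
\]
\end{thm}

This follows from a statement about individual levels, in which the arithmetic of $q$ enters through its largest prime factor $P^+(q)$. The number of primitive forms of level $q$ and weight at most $K$ has order $K^2\varphi(q)$.

\begin{thm}\label{t2}
There is an absolute constant $c$ with the following property. Let $\varepsilon>0$ and $Q\ge Q_0(\varepsilon)$. All but at most $\varepsilon Q$ of the integers $q\le Q$ satisfy
\[
\sum_{k\le K}Z_k(q)\le\varepsilon K^2\varphi(q)
\qquad\text{for every}\quad K\ge P^+(q)\exp\big(c(\log\log Q)^2\big).
\]
\end{thm}

In particular, for any $\theta>0$, weights up to $q^\theta$ are enough for a positive proportion of all levels. For prime levels we have explicit bounds.

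\begin{thm}\label{t3}
For every prime $p$ and every $K\ge2$,
\[
\sum_{k\le K}Z_k(p)\ll K^2p\Big(\frac1p+\frac p{\sqrt K}\Big).
\]
For all but $O(Q/(\log Q)^2)$ primes $p\le Q$, the same sum is $\ll K^2p/\log Q$ for every $K\ge p(\log Q)^6$. The implied constants are absolute.
\end{thm}

The average over the weight is essential to the method. We obtain nothing for a fixed weight and $q\to\infty$, and no lower bound for the non-zero values.

We do not use moments. Put
\[
\nu(q):=q\prod_{\ell\mid q}\Big(1+\frac1\ell\Big),\qquad
\delta(q,K):=\frac1{K^2\nu(q)}\sum_{k\le K}Z_k(q)\ll1 .
\]
The first and main step, Theorem \ref{main}, bounds $\delta(Np,K)$ in terms of $\delta(N,K_0)$, with constants independent of both $N$ and $p$. It is proved as follows.
\begin{itemize}
\item The even forms of level $Np$ with vanishing central value define a quotient $X$ of the completed homology of tame level $N$. A local multiplicity one property shows that the path $\{0,\infty\}$ is zero, integrally, in the coinvariants of $X$ under the compact diagonal torus.
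\item Hence the specializations of $X$ at level $N$ are quotients of explicit finitely generated groups. The ranks of these groups count vanishing central values at level $N$.
\item An inequality of commutative algebra bounds the Hilbert function of $X$ by these specializations. The Hilbert function in turn bounds the number of forms we started with.
\end{itemize}
In a second step we bound the torsion of these groups (Section \ref{s4}) and treat a fixed level (Section \ref{s5}). Theorems \ref{t1}--\ref{t3} then follow by adding the large prime factors of $q$ in decreasing order.

Several ideas come from earlier work. The local theory is due to Pa\v sk\=unas \cite{P10,P13,P15}. The role of $\{0,\infty\}$ as a functional on completed cohomology fixed by $\mat p001$ is developed by Colmez \& Wang \cite{CW}, following Emerton. Lemma \ref{sign} is a counterpart, for representations of $\PGL_2(\Q_p)$, of the local sign decomposition of Burungale, Kobayashi, Nakamura \& Ota \cite{BKNO}. Automorphic forms are counted through Iwasawa modules in \cite{CE,Hu}. The Hecke operators of Section \ref{s5} are modelled on the $p$-adic Waldspurger formula \cite{BDP,LZZ}. The change of prime in that section is in the spirit of the inductions of Khare--Wintenberger and Newton--Thorne \cite{NT}.

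\smallskip
\noindent{\bf Notation.}
The letters $p,\ell$ denote primes, $k=2\kappa$ is always even, and $\chi_D$ is the character of a fundamental discriminant $D$, with $D=1$ allowed. We write $\rk$ and $\len$ for rank and length over the coefficient ring. For each $p$ we identify $\C$ with $\overline\Q_p$. Implied constants are absolute unless a dependence is indicated.

\section{Modular symbols and auxiliary lemmas}\label{s2}

\subsection{Classical symbols}
Let $\Delta$ be the group of divisors of degree zero on $\mathbb P^1(\Q)$, and $\{a,b\}=(b)-(a)$. Let $V_k$ be the lattice of integer polynomials of degree at most $k-2$ in the representation $\Sym^{k-2}\otimes\det^{1-\kappa}$ of $\PGL_2$. The vector $v_k=z^{\kappa-1}$ is fixed by diagonal matrices, and antidiagonal matrices multiply it by $(-1)^{\kappa-1}$. Put
\[
\MS_k(N):=(V_k\otimes\Delta)_{\Gamma_0(N)} .
\]
The matrix $\eta=\mat{-1}001$ induces an involution $\iota$ of this group. A cusp form $f$ defines the functional
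\[
\lambda_f(v\otimes\{a,b\})=\int_a^bf(z)v(z)\,dz,
\]
with $\iota$-components $\lambda_f^\pm$. By the Eichler--Shimura isomorphism, $\Hom(\MS_k(N),\C)$ is the direct sum, as a Hecke module, of these two copies of $S_k(\Gamma_0(N))$ and an Eisenstein part of dimension at most $\nu(N)$.

We shall use the following theorem of Waldspurger and of Bump, Friedberg \& Hoffstein \cite{BFH}.
\begin{itemize}
\item[(T)] Let $f\in\HH_k^*(q)$, and let $S$ be a finite set of primes containing those dividing $q$. There are fundamental discriminants $D,D'$ with $\varepsilon_fD>0>\varepsilon_fD'$, whose characters equal $1$ on $S$, such that $L(\half,f\otimes\chi_D)\ne0$ and $L'(\half,f\otimes\chi_{D'})\ne0$.
\end{itemize}

\subsection{Completed symbols}
Let $p\nmid N$. Put $G=\PGL_2(\Q_p)$ and $U=\PGL_2(\Z_p)$. Let $U_n\subset U$ be the principal congruence subgroups and $U_0(p^a)\subset U$ the subgroup of matrices that are upper triangular modulo $p^a$. Put $I=U_0(p)$. Let $A\cong\Q_p^\times$ be the diagonal torus, $A_0=A\cap U$, $\alpha=\mat p001$ and $w=\mat0{-1}10$.

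Let $\OO$ be the ring of integers of a finite unramified extension of $\Q_p$, with residue field $\F$. Put $\Lambda=\OO[[U]]$, and let $\mm$ be the kernel of $\Lambda\to\F[U/U_1]$. For a compact $\Lambda$-module $X$ and a continuous representation $\sigma$ of $U$ on a finitely generated $\Z_p$-module, put
\[
X(\sigma):=(\sigma\otimes_{\Z_p}X)_U .
\]
We write $X(V_k)$ for $X(V_k\otimes\Z_p)$.

Let $\mathcal U^p$ be the adelic group of type $\Gamma_0(N)$ away from $p$, and
\[
M=M_N:=\varprojlim_n\big(\Delta\otimes\OO[\PGL_2(\mathbb A_f)/\mathcal U^pU_n]\big)_{\PGL_2(\Q)^+}.
\]
This is the completed homology of the modular curves relative to the cusps. The group $G$ acts by $g[\xi,x]=[\xi,xg^{-1}]$. Strong approximation gives $M=\Lambda\otimes_{\Gamma_0(N)}\Delta$. So $M$ is generated over $\Lambda$ by $\nu(N)$ Manin symbols, and
\[
M\big(V_k\otimes\Z_p[U/U_0(p^a)]\big)=(V_k\otimes M)_{U_0(p^a)}=\MS_k(Np^a)\otimes\OO .
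\]

The following maps commute with $G$:
\begin{itemize}
\item the Hecke operators $T_m$ with $(m,Np)=1$;
\item the degeneracy and transfer maps between different $N$;
\item the involution $\iota[\xi,x]=[\eta\xi,\eta x]$;
\item the involution $w_N$ given by right translation, away from $p$, by $W=\mat0{-1}N0$.
\end{itemize}
They induce the classical maps on modular symbols, up to the unit $m^{1-\kappa}$ in the case of $T_m$.

For $D$ prime to $Np$, let $b_a$ be the adelic matrix equal to $\mat{|D|}a01$ at the primes dividing $D$ and to $1$ elsewhere. Define
\[
e_D:=\sum_{a\bmod D}\chi_D(a)\,[\{0,\infty\},b_a]\in M,\qquad e:=e_1 .
\]
The rational matrices $\alpha$ and $\eta$ fix $\{0,\infty\}$, and $W$ reverses it. At the primes dividing $D$ they change the coset of $b_a$ into those of $b_{pa}$, $b_{-a}$ and $b_{a'}$, where $Naa'\equiv-1\bmod D$. Therefore
\begin{equation}\label{eD}
\alpha e_D=\chi_D(p)e_D,\qquad
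\iota e_D=\chi_D(-1)\,\eta e_D,\qquad
We_D=-\chi_D(-N)\,w_Ne_D .
\end{equation}
In $\MS_k(Np^a)\otimes\OO$ we have
\[
v_k\otimes e_D=\sum_a\chi_D(a)\mat{|D|}a01^{-1}\big(v_k\otimes\{0,\infty\}\big).
\]
So the Mellin transform gives, for every cusp form $f$ of this weight and level,
\begin{equation}\label{birch}
\lambda_f(v_k\otimes e_D)=c_k\,\chi_D(-1)\tau(\chi_D)\,L(\half,f\otimes\chi_D).
\end{equation}
Here $c_k\ne0$ depends only on $k$, and $\tau(\chi_D)$ is the Gauss sum. For $D>0$ we have $\tau(\chi_D)=\sqrt D$, and $\lambda_f$ may be replaced by $\lambda_f^+$.

\subsection{Counting by Hilbert functions}

\begin{lemma}\label{count}
Let $X$ be a finitely generated $\Lambda$-module, $T\ge2$ and $i\ge1$. With $t=i+\lceil24T/p\rceil$, we have
\[
i\sum_{k\le T}(k-1)\rk X(V_k)\le\len(X/\mm^tX).
\]
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the lattice of $\Z_p$-valued functions on $U$ in the $\Q_p$-span of the matrix coefficients of the $V_k$, $k\le T$. Each is of the form $\Phi(g)/\det(g)^m$, where $m=\lfloor T/2\rfloor$ and $\Phi$ is a form of degree $2m$ in the four entries. Let $\mathcal P'\subset\mathcal P$ be the sublattice where $\Phi$ has integral coefficients. Then $U_1$ acts trivially on $\mathcal P'/p$.

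The set $\GL_2(\Z_p)$ contains a product of four sets, each a union of $h\ge p/3$ classes modulo $p$. For odd $p$, take three entries to be non-zero squares and the fourth a non-square. For $p=2$, take the matrices congruent to $1$.

Apply Lagrange interpolation in each variable, at the first $2m+1$ positive integers of the corresponding set. The denominators have valuation at most $\sum_{j\ge0}T/(hp^j)\le6T/p$ per variable. So $p^{t-i}\mathcal P\subset\mathcal P'$, and hence $\mm^t\mathcal P\subset p^i\mathcal P$ after extending scalars to $\OO$.

The dual of $\mathcal P\otimes\OO$ is the image $\Lambda_T$ of $\Lambda$ in $\prod_{k\le T}\End(V_k\otimes\OO)$. This image has finite index, because the $V_k\otimes\Q_p$ are absolutely irreducible and pairwise distinct. Thus $\Lambda_T\otimes_\Lambda X$ has rank $\sum(k-1)\rk X(V_k)$, and its reduction modulo $p^i$ is a quotient of $X/\mm^tX$.
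\end{proof}

Call $X$ \emph{torsion} if it has rank zero over the Ore domain $\OO[[U_3]]$.

\begin{cor}\label{dich}
Let $X$ be a finitely generated $\Lambda$-module. If $X$ is torsion, then $\sum_{k\le K}k\rk X(V_k)\ll_XK^2$. Otherwise this sum, restricted to either parity of $\kappa$, is $\gg_XK^3$ for large $K$.
\end{cor}

\begin{proof}
The graded ring of $\OO[[U_3]]$ for its maximal ideal is a polynomial ring in four variables. A torsion module therefore has $\len(X/\mm^tX)\ll_Xt^3$, and we apply Lemma \ref{count} with $T=K$ and $i=\lceil K\rceil$.

If $X$ is not torsion, the sum $J$ of the images of all homomorphisms $X\to\Lambda$ is a non-zero two-sided ideal. It is the image of $X^r$ for some $r$. The group $U$ has no non-trivial finite normal subgroup, so $\Lambda$ is prime \cite[Theorem A]{AB}. By Goldie's theorem $J$ contains a regular element, so $\Lambda/J$ is torsion. Now use
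\[
r\rk X(V_k)\ge k-1-\rk(\Lambda/J)(V_k)
\]
and the first part.
\end{proof}

\section{Adding a prime to the level}\label{s3}

\subsection{Statement of the result}
Let $C_k(N)$ be the quotient of $\MS_k(N)$ by the subgroup generated by:
\begin{itemize}
\item[(a)] the images of the integral operators $\iota-1$ and $N^{\kappa-1}(w_N-(-1)^\kappa)$;
\item[(b)] the transfers from $\MS_k(N/\ell)$, for $\ell\mid N$;
\item[(c)] the classical Hecke translates $T_m(v_k\otimes\{0,\infty\})$, for $m\le kN^4$ prime to $N$.
\end{itemize}
This group does not depend on $p$. It satisfies
\begin{equation}\label{rank}
\rk C_k(N)\le Z_k(N)+\nu(N).
\end{equation}
Indeed, the cuspidal functionals that kill (a) and (b) are the combinations $\sum c_f\lambda_f^+$ with $f\in\HH_k^+(N)$. Such a combination kills (c) only if $\sum c_fL(\half,f)a_f(m)=0$ for the stated $m$. Removing the coefficients with $(m,N)>1$ gives forms of level dividing $N^3$. So Sturm's bound and strong multiplicity one force $c_fL(\half,f)=0$ for each $f$.

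Put
\[
\beta_p(N,K_0):=\frac1{K_0^2\,\nu(N)}\sum_{k\le K_0}\operatorname{ord}_p|C_k(N)_{\rm tors}| .
\]

\begin{thm}\label{main}
There is an absolute constant $C_0$ such that, for $p\ge5$, $p\nmid N$, $K_0\ge C_0p$ and $K\ge p$,
\[
\delta(Np,K)\ll\delta(N,K_0)+\frac1p+\frac p{K_0}+\frac pK\big(1+\beta_p(N,K_0)\big).
\]
The implied constant is absolute.
\end{thm}

\subsection{The structure of the blocks}
In this section $p\ge5$. Let $\mathfrak C$ be the category of Pontryagin duals of smooth $\OO$-torsion representations of $G$ that are locally of finite length. It contains $M$, because admissible representations are locally of finite length \cite[\S2.3]{Em}. It is a product of blocks \cite[\S1.1]{P13}, and we write $X=\prod X_\B$ accordingly. Only finitely many $M_\B$ are non-zero. We enlarge $\F$ so that the members of these blocks are absolutely irreducible.

A \emph{Serre weight} is an irreducible $\F_p$-representation of $U$. It is a twist of $\Sym^r\otimes\det^{-r/2}$ by a character of order at most $2$, with $r$ even and $0\le r\le p-1$. The weights of a block are those occurring in the $U$-socle of one of its members.

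Call a block \emph{good} if none of its weights has $r\in\{0,p-1\}$. By \cite{BL,Bre} and the list of blocks in \cite[\S1.1]{P13}, all weights of the other blocks have $r\in\{0,p-3,p-1\}$. A good block has exactly two weights $\sigma_1\ne\sigma_2$, each occurring once, and is of one of two types:
\begin{itemize}
\item[(ss)] $\B=\{\pi\}$, with $\pi$ supersingular;
\item[(ps)] $\B=\{\Ind\chi_1,\Ind\chi_2\}$. These are induced from the upper Borel subgroup, the product $\chi_1\chi_2$ is the reduction of $t\mapsto t|t|$ on $A$, and each $\chi_j^2$ is non-trivial on $A_0$. The weight $\sigma_j$ of $\Ind\chi_j$ depends only on $\chi_j|_{A_0}$.
\end{itemize}

For a good block, let $P$ be a projective envelope of $\bigoplus_{\pi\in\B}\pi^\vee$, and $E=\End(P)$. We use the following results of Pa\v sk\=unas \cite[Theorems 1.5--1.7, Proposition 5.16 and \S\S6--8]{P13}.
\begin{itemize}
\item[(P1)] The functor $X\mapsto\Hom(P,X)$ is an equivalence from the block to compact right $E$-modules, with inverse $-\mathbin{\widehat\otimes}_EP$. The $\Lambda$-module $P$ is projective, so $\sigma\mapsto P(\sigma)$ is exact.
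\item[(P2)] In type (ss), $E\cong\OO[[x,y,z]]$. We put $R=E$.
\item[(P3)] In type (ps), $P=P_1\oplus P_2$ and the centre of $E$ is $R_0\cong\OO[[c,y,z]]$. There is $u\in E$ interchanging the two summands, with $u^2=c$, such that $E$ is free over $R_0$ on the two idempotents and their products with $u$. We put $R=R_0[u]\cong\OO[[u,y,z]]$.

The quotient $P_j/uP_{3-j}$ is dual to $\Ind J_j$, where $J_j$ is an injective envelope of the $A$-module $\chi_j$. The ring $R/u$ acts on it as $\End(J_j)$, the deformation ring of $\chi_j$. The two universal characters have product $t\mapsto t|t|$.
\end{itemize}

In both types $R$ is a power series ring in three variables, and $P\otimes_R\F=\bigoplus\pi^\vee$. If $X$ lies in the block and is finitely generated over $\Lambda$, then $\nn=\Hom(P,X)$ is finitely generated over $R$. We put
\[
X^\sharp:=\nn\otimes_RP .
\]
In type (ss), $X^\sharp=X$. In type (ps), the idempotents give $X^\sharp$ a grading by $\Z/2$. The even part is $X$, and $u$ is odd. Consequently
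\begin{equation}\label{sharp}
\len\big(X^\sharp(\sigma)/p^i\big)\le2\len\big(X(\sigma)/p^i\big)+\len\big((X^\sharp/u)(\sigma)/p^i\big).
\end{equation}

\subsection{Auxiliary lemmas}

\begin{lemma}\label{weights}
Let $\B$ be good. Then $P(\sigma)=0$ for a Serre weight $\sigma\ne\sigma_1,\sigma_2$. Moreover $P(\sigma_j)\cong R/\qq_j$, where $\qq_j=(p,x_j,y_j)$ for a suitable system of variables $x_j,y_j,z_j$ of $R$.

In type (ss), $\nn/\qq_j\nn=X(\sigma_j)$. In type (ps), $u\in\qq_1=\qq_2$ and $\nn/\qq_j\nn=X(\sigma_1)\oplus X(\sigma_2)$.
\end{lemma}

\begin{proof}
We have $P(\sigma)\otimes_R\F=\bigoplus\pi^\vee(\sigma)$. By Nakayama's lemma, $P(\sigma)$ is cyclic if $\sigma=\sigma_j$ and zero otherwise.

The dual of $P(\sigma_j)$ is $\Hom_G(\cInd_U^G\sigma_j,P^\vee)$. By \cite{BL,Bre}, the compact induction is free over its Hecke algebra $\F[T]$ and has irreducible fibres. Exactly one fibre, say at $T=\lambda$, lies in $\B$. Since $P^\vee$ is an injective envelope, the homomorphisms killed by $(T-\lambda)^m$ form a space of dimension $m$, and every homomorphism is killed by some such power. So $P(\sigma_j)$ is free of rank one over $\F[[T-\lambda]]$. The ring $R$ commutes with $T$, so it acts through a map to $\F[[T-\lambda]]$. This map is surjective because the module is cyclic. This gives the form of $\qq_j$.

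In type (ps) the same count shows that $P_{3-j}(\sigma_j)=0$. So $u$ kills $P(\sigma_j)$, and by (P3) its dual is $\Hom_{A_0}(\chi_j,J_j)$. Thus $\qq_j$ defines the locus where $p=u=0$ and the universal deformation of $\chi_j$ is constant on $A_0$. This locus is the same for both $j$. The formulas for $\nn/\qq_j\nn$ follow from $X(\sigma_j)=\nn\otimes_EP(\sigma_j)$.
\end{proof}

Let $U^+\cong\Z_p$ be the upper unipotent subgroup of $U$.

\begin{lemma}\label{ord}
Let $X$ be a quotient of $M$ in $\mathfrak C$, and let $\sigma$ be a $\Z_p$-lattice with an action of $U$. Then
\[
\sum_{\B\text{ of type (ps)}}\len\big((X_\B^\sharp/u)(\sigma)/p^i\big)\le2p\,\nu(N)\len(\sigma_{U^+}/p^i).
\]
For $\sigma=V_k$ the last length is at most $i+k/(p-1)$.
\end{lemma}

\begin{proof}
By (P3) and Frobenius reciprocity, $(P_j/uP_{3-j})(\sigma/p^i)$ is dual to $\Hom_{A_0}(\sigma_{U^+}/p^i,J_j)$. It is therefore filtered by quotients of $R/\qq_j$, one for each composition factor $\xi$ of $\sigma_{U^+}/p^i$ equal to $\chi_j|_{A_0}$.

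After tensoring with $\nn$, each of these contributes at most $\dim X_\B(\sigma_1)+\dim X_\B(\sigma_2)$. The two weights are determined by $\xi$. So the sum over the blocks is at most $\dim M(\sigma_1)+\dim M(\sigma_2)\le2p\nu(N)$ for each $\xi$.

Finally, the difference operator on $V_k$ sends $z^m$ to $mz^{m-1}+\cdots$. Its cokernel has rank one and torsion of order $(k-2)!$.
\end{proof}

\begin{lemma}\label{mult}
Fix a Serre weight and a parity. The multiplicity of the weight in $V_k/p$ tends to infinity with $k$. If $K_0\ge C_0p$, its multiplicity in the sum of the $V_k/p$, over $k\le K_0$ with $\kappa$ of the given parity, is $\gg K_0^2/p^2$.
\end{lemma}

\begin{proof}
Let $\Pi_b$ be the representation of $\PGL_2(\F_p)$ induced from the character $t\mapsto t^b$ of the torus. Each Serre weight occurs in some $\Pi_b$, and $\Pi_{\pm b}$ have the same constituents.

Filter the binary forms of degree $k-2$ by divisibility by the powers of Dickson's invariant $X^pY-XY^p$. If $k-2-a(p+1)\ge p$, the $a$-th quotient is the space of all functions on $\F_p^2\setminus\{0\}$ homogeneous of that degree, twisted by $\det^{a+1-\kappa}$. This is $\Pi_{\pm(\kappa-1-a)}$. The first assertion follows.

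For the second, there are $\gg K_0^2/p^2$ pairs $(\kappa,a)$ with $K_0/4\le\kappa\le K_0/2$, $0\le a\le K_0/(8p)$, $\kappa$ of the given parity, and $\kappa-1-a\equiv b\bmod{p-1}$.
\end{proof}

The next lemma plays the part of Jensen's inequality. It is proved by Serre's reduction to the diagonal.

\begin{lemma}\label{jensen}
Let $R=\OO[[x,y,z]]$ and $\qq=(p,x,y)$. Let $\nn$ and $Y$ be finitely generated $R$-modules, with $\nn/\qq\nn$ finite and $Y$ flat over $\OO$. Suppose that $(Y/pY)_\qq$ is killed by $\qq^6$ and has length $\mu$ over $R_\qq$. Then, for $i\ge1$,
\[
\mu\len\big(\nn/(p^i,x^i,y^i)\nn\big)\le49\,i^2\len(\nn\otimes_RY/p^iY).
\]
\end{lemma}

\begin{proof}
Put $B=\nn\mathbin{\widehat\otimes}_\OO Y/p^iY$ and $s_1=x\otimes1-1\otimes x$. Define $s_2,s_3$ in the same way from $y,z$. Then $B/(s_1,s_2,s_3)B=\nn\otimes_RY/p^iY$. Filtering by monomials gives
\begin{equation}\label{filt}
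\len\big(B/(s_1^{7i},s_2^{7i},s_3)B\big)\le49\,i^2\len(\nn\otimes_RY/p^iY).
\end{equation}

Put $\bar\nn=\nn/(p^i,x^i,y^i)\nn$, $\bar Y=Y/(p^i,x^{6i},y^{6i})Y$ and $\bar B=\bar\nn\otimes_\OO\bar Y$. This is a quotient of $B$ killed by $s_1^{7i}$ and $s_2^{7i}$. So the left side of \eqref{filt} is at least the index
\[
\operatorname{ind}(\bar B):=\len(\bar B/s_3\bar B)-\len(\ker s_3|_{\bar B}).
\]
The index is additive, and vanishes on finite modules.

By hypothesis $\bar Y_\qq=(Y/p^iY)_\qq$, which is flat over $\OO/p^i$. So a composition series of $\bar\nn$ filters $\bar B$, up to finite modules, by $\len(\bar\nn)$ copies of $\bar Y/p\bar Y$. On each copy $s_3$ acts as $-z$. The module $\bar Y/p\bar Y$ has rank $\mu$ over $\F[[z]]$, so its index is $\mu$. Hence $\operatorname{ind}(\bar B)=\mu\len(\bar\nn)$.
\end{proof}

\begin{lemma}\label{hilbert}
Let $X$ lie in a good block and be finitely generated over $\Lambda$. Let $\sigma$ be a finite direct sum of lattices $V_k$, such that every Serre weight occurs at least $\mu\ge1$ times in $\sigma/p$. Then, for $t\ge1$,
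\[
\len(X/\mm^tX)\ll\frac{pt^3}\mu\len\big(X^\sharp(\sigma)/p^{3t}\big).
\]
\end{lemma}

\begin{proof}
We first show that $\dim\pi^\vee/\mm^t\pi^\vee\le4(pt+1)$ for $\pi\in\B$. Let $I_1$ be the Sylow pro-$p$ subgroup of $I$, and $\mathfrak i$ the augmentation ideal of $\F[[I_1]]$. There is an $I$-module $L$ with $\mathfrak iL\subset\pi^\vee\subset L$ that is a sum of at most four $I$-modules, each cyclic over the Iwasawa algebra of a subgroup $\Z_p\subset I_1$. For a principal series take $L=\pi^\vee$, decomposed along the two $I$-orbits on $\mathbb P^1(\Q_p)$. For supersingular $\pi$ this is the dual of \cite[Theorem 1.2, Proposition 4.7 and Lemma 4.10]{P10}.

Since $I_1/U_1$ has order $p$, we have $\mm^t\pi^\vee\supset\mathfrak i^{pt}\pi^\vee\supset\mathfrak i^{pt+1}L$. This proves the bound.

By Nakayama's lemma, $P/\mm^tP$ is therefore generated over $R$ by $O(pt)$ elements. The algebra $\F_p[\PGL_2(\F_p)]$ has Loewy length three. So Lemma \ref{weights} shows that $(\qq_1\qq_2)^3$ kills $P(\rho)$ for every $\F_p$-representation $\rho$ of $\PGL_2(\F_p)$. Hence $(\qq_1\qq_2)^{3t}$ kills $P/\mm^tP$.

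Put $\mathfrak j_j=(p^{3t},x_j^{3t},y_j^{3t})\subset\qq_j^{3t}$. As $X$ is a summand of $X^\sharp$ and $\mathfrak j_1$ has three generators,
\[
\len(X/\mm^tX)\ll pt\len(\nn/\mathfrak j_1\mathfrak j_2\nn)
\le pt\big(\len(\nn/\mathfrak j_1\nn)+3\len(\nn/\mathfrak j_2\nn)\big).
\]
Now apply Lemma \ref{jensen} to $Y=P(\sigma)$, with $\qq=\qq_j$ and $i=3t$. The module $Y$ is $\OO$-flat by (P1). Its reduction $P(\sigma/p)$ is killed by $(\qq_1\qq_2)^3$, and has length at least $\mu$ at $\qq_j$ by exactness.
\end{proof}

\subsection{The path $\{0,\infty\}$ in a good block}
For $X\in\mathfrak C$, put
\[
F(X):=(X_{A_0})^{\alpha=1}.
\]
The involution $w$ splits this module into eigenspaces $F^\pm(X)$. Note that $W\in wA_0$.

\begin{lemma}\label{exact}
On a good block, the functors $X\mapsto X_{A_0}$ and $F^\pm$ are exact, and $\sum_{\pi\in\B}\dim F(\pi^\vee)=2$.
\end{lemma}

\begin{proof}
For exactness it is enough to show that $H_1(A_0,X)=0$ and that $\alpha-1$ is surjective on $X_{A_0}$. These properties pass to extensions and to inverse limits of compact modules. So we may take $X=\pi^\vee$ with $\pi\in\B$.

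Let $\pi=\Ind\chi$. The orbits of $A$ on $\mathbb P^1(\Q_p)$ give an exact sequence of $A$-modules
\[
0\to C_c^\infty(A,\F)\to\pi\to\chi\oplus\chi^{-1}\to0 .
\]
The last term has no $A_0$-cohomology, since $\chi$ is non-trivial on the roots of unity in $A_0$. Hence $H^1(A_0,\pi)=0$ and $\pi^{A_0}\cong\F[\alpha^{\pm1}]$. By duality both properties hold, and $\dim F(\pi^\vee)=1$.

Let $\pi$ be supersingular. By \cite{Be}, there is an isomorphism of $A$-modules $\pi^\vee\cong\varprojlim_\psi\mathbf D^\sharp$. Here $\mathbf D$ is the $(\varphi,\Gamma)$-module of an absolutely irreducible two-dimensional representation $\bar\rho$ of $\operatorname{Gal}(\overline\Q_p/\Q_p)$, and $\mathbf D^\sharp$ is Colmez's lattice. The group $A_0$ acts through $\Gamma$, and $\alpha$ acts by the shift. We have $\mathbf D^\Gamma=0$, since $\bar\rho$ has no unramified subrepresentation. So $H_1(A_0,\pi^\vee)=0$.

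The kernel and cokernel of $\psi-1$ on $\mathbf D^\sharp$ are the same as on $\mathbf D$ \cite[\S II.5]{Co}. They are the Iwasawa cohomology groups $H^1_{\rm Iw}(\bar\rho)$ and $H^2_{\rm Iw}(\bar\rho)=0$. So $\alpha-1$ is surjective on $\pi^\vee$, with kernel $H^1_{\rm Iw}(\bar\rho)$. Taking $A_0$-coinvariants, we get
\[
F(\pi^\vee)=H^1_{\rm Iw}(\bar\rho)_\Gamma=H^1(\Q_p,\bar\rho),
\]
which has dimension $2$.
\end{proof}

\begin{lemma}\label{sign}
If $\B$ is good and $M_\B\ne0$, then $\sum_{\pi\in\B}\dim F^\pm(\pi^\vee)=1$ for each sign.
\end{lemma}

\begin{proof}
By Lemma \ref{exact}, it is enough to show that neither $F^+$ nor $F^-$ vanishes on the whole block.

We first show that $M_\B$ is projective over $\Lambda$. Let $\sigma$ be a Serre weight. The group $\Tor_1^\Lambda(\sigma\otimes\F,M)$ is a quotient of $H_1(\Gamma_0(N),\sigma\otimes\Delta)\otimes\F$. By Poincar\'e duality the latter is $\sigma^{\Gamma_0(N)}\otimes\F$, which is zero if $\dim\sigma>1$. If $\dim\sigma=1$, then $P(\sigma)=0$, and a projective resolution inside the block shows that $\Tor_1^\Lambda(\sigma\otimes\F,M_\B)=0$. This proves projectivity.

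Some Serre weight has $M_\B(\sigma)\ne0$. By Lemma \ref{mult}, we get $\rk M_\B(V_k)>\nu(N)$ for every large $k$. So the eigensystem of some $f\in\HH_k^*(N')$, with $N'\mid N$, occurs in $M_\B(V_k)$.

The $f$-part of $M(V_k)\otimes\overline\Q_p$ is spanned by the images of the $f$-part of $M_{N'}(V_k)\otimes\overline\Q_p$ under degeneracy maps. These commute with $G$, so the idempotent of $\B$ is non-zero on the latter space. The Galois action on completed homology also commutes with $G$, and it makes this space an irreducible two-dimensional representation. So the idempotent acts on it as the identity.

By (T), choose $D$ prime to $Np$ with $\chi_D(p)=1$ and $L(\half,f\otimes\chi_D)\ne0$. By \eqref{eD} and \eqref{birch}, the functional $m\mapsto\lambda_f(v_k\otimes m)$ is non-zero on $F((M_{N'})_\B)$. As $w\in U$, it transforms under $w$ by $(-1)^{\kappa-1}$. Both parities of $\kappa$ are available.
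\end{proof}

Put $\tau_k=V_k\otimes\Z_p[U/I]$, and let $f\in\HH_k^+(Np)$. By multiplicity one, $\lambda_f^+$ spans the space of $\iota$-invariant functionals on $M(\tau_k)$ with the eigenvalues of $f$. The centre of $\mathfrak C$ therefore acts on it by a character. This attaches a block to $f$ and, in type (ps), a value $c(f)$ of $c$. Call $f$ \emph{regular} if its block is good and, in type (ps), $c(f)\ne0$.

\begin{lemma}\label{irreg}
The number of $f\in\HH_k^+(Np)$ that are not regular is $\ll(k+p)\nu(N)$.
\end{lemma}

\begin{proof}
The representation $\tau_k/p$ is filtered by the $\Pi_b$ with $|b|<\kappa$. So each Serre weight occurs in it $O(1+k/p)$ times. The blocks that are not good have $O(1)$ weights in all. If $\sigma$ is not one of these, then $M_\B(\sigma)=0$ for such $\B$, since a copy of $\sigma$ in $M_\B^\vee$ would embed in a member of $\B$. As $\dim M(\sigma)\le p\nu(N)$, these blocks contribute $O((k+p)\nu(N))$ to the rank of $M(\tau_k)$.

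If $c(f)=0$, then $\lambda_f^+$ factors through $(M_\B/c)(\tau_k)$. This is a summand of $(M_\B^\sharp/u^2)(\tau_k)$. Since $(\tau_k)_{U^+}$ has rank $2$, Lemma \ref{ord} with $i\to\infty$ bounds the sum of these ranks by $8p\nu(N)$.
\end{proof}

Scale $\lambda_f^+$ to take values in the integers $\OO'$ of a finite extension of $\OO[1/p]$ containing the eigenvalues of $f$. Define
\[
X_f:=(M\otimes_\OO\OO')\big/\{m:\lambda_f^+(v\otimes gm)=0\text{ for all }v\in V_k,\ g\in G\}.
\]
This is a torsion-free object in the block of $f$. The $T_m$, the involution $w_N$ and the centre of $\mathfrak C$ act on it by scalars, and $\iota$ acts trivially. The transfers from the $M_{N/\ell}$ vanish in it, because $f$ is new.

\begin{lemma}\label{vanish}
If $f$ is regular and $L(\half,f)=0$, then $e$ has image zero in $(X_f)_{A_0}$.
\end{lemma}

\begin{proof}
Since $f$ is regular, the fibre of $E$ at the character attached to $f$ is the field $\OO'[1/p]$ in type (ss), and the algebra of $2\times2$ matrices over it in type (ps). So $\Hom(P,X_f)[1/p]$ is a direct sum of $r$ copies of the simple module. Then $r$ divides the dimension of $X_f(\tau_k)[1/p]$, which is $1$ by multiplicity one.

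Thus $r=1$. Each $\pi^\vee$, for $\pi\in\B$, then occurs exactly once in the reduction of $X_f$ modulo the maximal ideal of $\OO'$. By Lemmas \ref{exact} and \ref{sign}, both $F^\pm(X_f)$ are free of rank one over $\OO'$.

Let $s$ be the eigenvalue of $w_N$ on $X_f$. Since $f$ is even, (T) gives $D>0$ with $\chi_D(\ell)=1$ for all $\ell\mid Np$ and $L(\half,f\otimes\chi_D)\ne0$. By \eqref{eD}, the images of $e$ and $e_D$ both lie in $F^{-s}(X_f)$. By \eqref{birch}, the functional $m\mapsto\lambda_f^+(v_k\otimes m)$ is non-zero at $e_D$, so it is injective on this module. It vanishes at $e$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Write $\nu=\nu(N)$, $\beta=\beta_p(N,K_0)$ and $\delta_0=\delta(N,K_0)+p/K_0$. Fix $s=\pm1$. Let $\mathcal Z_k$ be the set of regular $f\in\HH_k^+(Np)$ with $L(\half,f)=0$ and $w_N$-eigenvalue $s$. Put
\[
X:=\operatorname{image}\Big(M\to\bigoplus_{k\le K}\bigoplus_{f\in\mathcal Z_k}X_f\Big).
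\]
By Lemma \ref{exact}, $X_{A_0}$ injects into the sum of the $(X_f)_{A_0}$. So $e$ vanishes in $X_{A_0}$, by Lemma \ref{vanish}. In particular $v_k\otimes e=0$ in $X(V_k)$ for \emph{every} $k$.

The kernel of $M(V_k)\to X(V_k)$ is stable under $T_m$ for $(m,Np)=1$. It is also stable under the classical $T_p$. Indeed, $T_p$ is given by
\[
v\otimes m\mapsto\sum_g\Sym^{k-2}(g)v\otimes gm,
\]
where $g$ runs over $\mat p001$ and the $\mat1j0p$ with $0\le j<p$, and this formula is functorial in the $G$-module. The relations (a), (b) and (c) therefore hold in $X(V_k)$ when $(-1)^\kappa=s$:
\begin{equation}\label{control}
X(V_k)\text{ is a quotient of }C_k(N)\otimes\OO\qquad\text{if }(-1)^\kappa=s .
\end{equation}

Let $\sigma$ be the sum of the $V_k$ with $k\le K_0$ and $(-1)^\kappa=s$. By \eqref{rank}, \eqref{sharp}, \eqref{control} and Lemma \ref{ord},
\begin{align*}
\sum_\B\len\big(X_\B^\sharp(\sigma)/p^{3t}\big)
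&\ll\sum_{k\le K_0}\Big(t\big(Z_k(N)+\nu\big)+\operatorname{ord}_p|C_k(N)_{\rm tors}|+p\nu\Big(t+\frac kp\Big)\Big)\\
&\ll K_0^2\nu\,(t\delta_0+1+\beta).
\end{align*}
Lemmas \ref{mult} and \ref{hilbert} now give
\begin{equation}\label{HX}
\len(X/\mm^tX)\ll p^3t^3\nu\,(t\delta_0+1+\beta).
\end{equation}

The functionals $\lambda_f^+$, for $f\in\mathcal Z_k$, are linearly independent and factor through $X(\tau_k)$. Let $p\le T\le K$. Apply Lemma \ref{count} to $X\otimes\Z_p[U/I]$ with $i=\lceil T/p\rceil$, so that $t\asymp T/p$. Since $U_1$ acts trivially on $\Z_p[U/I]$, we obtain from \eqref{HX}
\[
\sum_{k\le T}(k-1)|\mathcal Z_k|\le\frac{p+1}i\len(X/\mm^tX)
\ll T^3p\nu\Big(\delta_0+\frac pT(1+\beta)\Big).
\]
Divide by $T$ and sum over the values $T=K/2^j\ge p$. The weights $k\le p$ contribute $O(p^3\nu)$ trivially. Hence
\[
\sum_{k\le K}|\mathcal Z_k|\ll K^2p\nu\Big(\delta_0+\frac pK(1+\beta)\Big).
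\]
By Lemma \ref{irreg}, the forms of weight at most $K$ that are not regular number $O(K^2\nu)$. Adding these and the two signs $s$, and dividing by $K^2\nu(Np)$, we get the theorem.\qed

\section{Estimate of the torsion}\label{s4}

\begin{prop}\label{height}
We have $\log|C_k(N)_{\rm tors}|\ll k^2\nu(N)\log(kN)$. Consequently, for $K_0\ge2$,
\[
\sum_p\beta_p(N,K_0)\log p\ll K_0\log(K_0N).
\]
\end{prop}

\begin{proof}
Choose representatives $g$ of $\Gamma_0(N)\backslash\mathrm{SL}_2(\Z)$ with entries at most $(2N)^{O(1)}$. Manin's presentation of $\MS_k(N)$ has the $n=(k-1)\nu(N)$ generators $g(z^j\otimes\{0,\infty\})$. Its two-term and three-term relations have coefficients $O(2^k)$.

Apply the maps in (a) and (b) to Manin generators. Each resulting element, and each element of (c), is a sum of at most $(kN)^{O(1)}$ symbols $v\otimes\{a,b\}$. Here $v$ has coefficients at most $(kN)^{O(k)}$, and the cusps have height at most $(kN)^{O(1)}$. By continued fractions, $\{a,b\}$ is a sum of $O(\log kN)$ paths $\pm\gamma\{0,\infty\}$, with $\gamma\in\mathrm{SL}_2(\Z)$ of height at most $(kN)^{O(1)}$.

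So $C_k(N)$ is the quotient of $\Z^n$ by integer vectors of length at most $(kN)^{O(k)}$. The order of its torsion subgroup divides every non-zero minor of maximal size of the matrix of these vectors. Hadamard's inequality bounds such a minor by $(kN)^{O(kn)}$.
\end{proof}

\section{The case of a fixed level}\label{s5}

Because of the term $1/p$, Theorem \ref{main} is of no use for small primes. They are handled by the following statement, which needs no uniformity.

\begin{prop}\label{fixed}
For every $q\ge1$ we have $\delta(q,K)\ll_q1/K$.
\end{prop}

In this section $p$ is any prime, $p\nmid N$ and $\OO=\Z_p$. Implied constants may depend on $N$ and $p$.

Let $\T$ be the closed algebra generated by the $T_m$, $(m,Np)=1$, in the endomorphism ring of $\bigoplus_{N'\mid N}M_{N'}$. It is compact and commutative. A primitive form $f$ whose level divides some $Np^a$ defines a continuous character $h\mapsto h(f)$ of $\T$.

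Call a pair $(D,d)$ of coprime fundamental discriminants \emph{admissible} if $D>0>d$ and $\chi_D(\ell)=\chi_d(\ell)=1$ for all $\ell\mid6Np$.

\subsection{Hecke operators attached to Heegner points}

\begin{lemma}\label{heegner}
There are elements $h_{D,d}\in\T$, indexed by the admissible pairs, with the following properties for every primitive form $f$ of weight $2$ and level dividing some $Np^a$. First, $h_{D,d}(f)\ne0$ for some pair. Secondly, for all pairs,
\begin{equation}\label{relation}
h_{D,d}(f)^2\,L(\half,f)=h_{1,d}(f)^2\,\sqrt D\,L(\half,f\otimes\chi_D).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be the genus character of $\Q(\sqrt{Dd})$ attached to $(D,d)$. Choose a prime of this field above each $\ell\mid Np$, taking at $p$ the one given by our embedding. These choices define compatible Heegner points $x_{\mathfrak c}$, indexed by the ideal classes, on all the $X_0(q)$ with $q\mid(Np)^\infty$. Put
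\[
y=y_{D,d}=\sum_{\mathfrak c}\chi(\mathfrak c)\big((x_{\mathfrak c})-(\infty)\big)\in J_0(q).
\]
This point is defined over $\Q(\sqrt D,\sqrt d)\subset\Q_p$.

For a cusp form $\phi$ of weight $2$, let $\log_\phi$ be the $p$-adic logarithm along $2\pi i\phi(z)dz$. The degeneracy maps translate the classes $\mathfrak c$ by products of the chosen primes, on which $\chi$ is trivial. So $\log_{\phi(rz)}y=r^{-1}\log_\phi y$ for $r\mid(Np)^\infty$. Let $f^\flat$ be obtained from $f$ by removing the coefficients with $(m,Np)>1$. Then
\begin{equation}\label{euler}
\log_{f^\flat}y=\mathcal E_f\log_fy,\qquad\mathcal E_f=\prod_{\ell\mid Np}L_\ell(\half,f)^{-1}\ne0 .
\end{equation}

\emph{A uniform bound.} We claim that there is $b$, depending only on $p$, such that $p^b\log_\phi y\in\Z_p$ whenever $\phi$ has coefficients in $\Z_p$ and $a_\phi(m)=0$ for all $m$ divisible by $p$.

Replace the level by a multiple $q$ that is divisible by $p$ and has prime-to-$p$ part at least $5$. Let $\mathcal X$ be the smooth curve over $\Z_p$ classifying generalized elliptic curves with an embedding of $\mu_q$ \cite[\S\S9.3, 12.3]{DI}. By the $q$-expansion principle, $\phi$ gives a regular differential on $\mathcal X$. The point $x_{\mathfrak c}$ is ordinary, and its subgroup at $p$ is the connected one. So it lifts to a point $x$ of $\mathcal X$ over $W(\overline\F_p)$.

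Put $\mathcal I(x')=\log_\phi((x')-(\infty))$. By the N\'eron mapping property, the residue disc of $x$ maps into a coset of the formal group of the Jacobian. So, in a parameter $t$ of this disc centred at $x$,
\[
\mathcal I(x')-\mathcal I(x)=\sum_{j\ge1}b_j\,t(x')^j/j,\qquad b_j\in W(\overline\F_p).
\]

Let $\mathcal A$ be the elliptic curve at $x$. The \'etale isogeny $\mathcal A/\mu_p\to\mathcal A$ equips $\mathcal A/\mu_p$ with a level structure. Its image under the Hecke correspondence at $p$ consists of $p$ points $x'$, the quotients by the \'etale subgroups of order $p$. They lie in a single residue disc, and one of them is $x$. Each has degree less than $p$ over $W(\overline\F_p)[1/p]$, so $|t(x')|\le|p|^{1/p}$. Thus $\mathcal I(x')-\mathcal I(x)$ is bounded in terms of $p$ alone.

This correspondence kills $\phi$, so $\sum\mathcal I(x')=0$. Hence $p\,\mathcal I(x)$ is bounded in terms of $p$, which proves the claim.

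\emph{Construction.} Let $\T_a$ be the image of $\T$ under the characters of the primitive forms of weight $2$ and level dividing $Np^a$. For $\theta\in\Hom(\T_a,\Z_p)$, the series
\[
\phi_\theta=\sum_{(m,Np)=1}\theta(T_m)e(mz)
\]
is a linear combination of the $f^\flat$. By the claim, $\theta\mapsto p^b\log_{\phi_\theta}y$ takes values in $\Z_p$, so it is an element of $\T_a$. These elements are compatible as $a$ grows. By compactness and \eqref{euler}, there is $h_{D,d}\in\T$ with
\[
h_{D,d}(f)=p^b\,\mathcal E_f\log_fy_{D,d}
\]
for all $f$ as in the statement.

\emph{The two properties.} Let $A_f$ be the quotient attached to $f$ of the Jacobian at the level of $f$. Let $\hat h_f$ be the $f$-component of the absolute N\'eron--Tate height. The Gross--Zagier formula \cite[Theorem I.6.3]{GZ} reads
\begin{equation}\label{GZ}
\sqrt{|Dd|}\;\frac{d}{ds}\Big(L(s,f\otimes\chi_D)L(s,f\otimes\chi_d)\Big)\Big|_{s=1/2}=\gamma_f\,\hat h_f(y_{D,d}),
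\end{equation}
where $\gamma_f\ne0$ does not depend on the pair.

By (T), some $y_{D,d}$ has infinite order in $A_f$. The Hecke field $\Q(f)$ is totally real, of degree $\dim A_f$. For such an abelian variety, an algebraic point of infinite order has non-zero $p$-adic logarithm along every eigendifferential. This is \cite[Theorem 1.1]{BSW}, a consequence of the $p$-adic analytic subgroup theorem. It gives the first property.

If $f$ is odd, both $L$-values in \eqref{relation} vanish. If $f$ is even and $L'(\half,f\otimes\chi_d)=0$, then $y_{D,d}$ and $y_{1,d}$ are torsion in $A_f$, and both sides vanish again.

In the remaining case, apply the theorem of Kolyvagin \& Logachev \cite{KL} to the twists of $f$. The $\chi_d$-eigenspace of $A_f(\overline\Q)\otimes\Q$ is a line over $\Q(f)$, with generator $y_0$ say. The $\chi_D$-eigenspace is zero if $L(\half,f\otimes\chi_D)\ne0$. The image of $y_{D,d}$ lies in the sum of these two eigenspaces, and by \eqref{GZ} it is zero if $L(\half,f\otimes\chi_D)=0$. So it always equals $r_Dy_0$ with $r_D\in\Q(f)$. Both $h_{D,d}(f)^2$ and $\sqrt D\,L(\half,f\otimes\chi_D)$ are then equal to $r_D^2$ times a factor independent of $D$. This proves \eqref{relation}.
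\end{proof}

\subsection{Passage to higher weight}

\begin{lemma}\label{allk}
The identity \eqref{relation} holds for every $f\in\HH_k^*(N'p^a)$, with $N'\mid N$ and any even $k$.
\end{lemma}

\begin{proof}
Put $m=h_{D,d}^2\,e-h_{1,d}^2\,e_D\in M_{N'}$. By \eqref{birch} we must show that $\lambda_f(v_k\otimes m)=0$.

Let $\rho_f$ be the $p$-adic Galois representation of $f$. There is $g\in\operatorname{Gal}(\overline\Q/\Q(\mu_{Np^\infty}))$ with $\operatorname{tr}\rho_f(g)\ne2$. Otherwise this normal subgroup would act unipotently, hence trivially, and the absolutely irreducible $\rho_f$ would have abelian image. By Chebotarev's theorem there are primes $\ell_n\equiv1\bmod Np^{2n}$ such that, with $\theta_n=T_{\ell_n}-\ell_n-1$, the numbers $\theta_n(f)$ have bounded valuation.

The element $\alpha^{-n}$ fixes $m$ and identifies $(M_{N'})_{A_0U_n}$ with $\MS_2(N'p^{2n})\otimes\Z_p$. The cusp forms of this weight and level are spanned by forms $\phi(rz)$, with $\phi$ primitive and $\chi_D(r)=1$. By \eqref{birch} and Lemma \ref{heegner}, their functionals vanish on $m$. So do the two $\iota$-components of each, since $\iota$ fixes the image of $m$. The operator $\theta_n$ kills the Eisenstein functionals, and the torsion of $\MS_2$ is killed by $6$. So $6\theta_nm=0$ in $(M_{N'})_{A_0U_n}$.

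Scale $\lambda_f$ to be integral. For $n\ge a$, the functional $\lambda_f(v_k\otimes\cdot)$ is invariant under $A_0U_n$ modulo $p^n$. Hence
\[
6\,\theta_n(f)\,\lambda_f(v_k\otimes m)\equiv0\pmod{p^n}.
\]
Let $n\to\infty$.
\end{proof}

\subsection{End of the proof of Proposition \ref{fixed}}
Let $\fa\subset\T$ be the ideal generated by the $h_{1,d}$, and $\fb$ the ideal generated by all the $h_{D,d}$. For a primitive form $f$ as in Lemma \ref{allk}, that lemma and (T) give
\begin{align}
\varepsilon_f=1,\ L(\half,f)=0&\ \Longrightarrow\ \fa(f)=0,\label{i1}\\
\fa(f)=0&\ \Longrightarrow\ L(\half,f)=0\ \text{ or }\ \fb(f)=0.\label{i2}
\end{align}
Call a set of primitive forms \emph{sparse} if the sum of $k$ over its members of weight $k\le K$ is $O(K^2)$. By dyadic summation, a sparse set has $O(K)$ members of weight at most $K$.

\smallskip
\emph{Step 1. For $N'\mid N$, the forms of level $N'$ with $\fb(f)=0$ form a sparse set.}

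By Lemma \ref{heegner}, no cuspidal eigensystem occurs in $(M_{N'}/\fb M_{N'})_{U_n}\otimes\overline\Q_p$. Its dimension is therefore at most the number of cusps, which is $O(p^{2n})$. By Harris's theorem \cite[Theorem 2.1]{BLLS}, the $U_n$-coinvariants of a module that is not torsion have rank $\gg p^{3n}$. So $M_{N'}/\fb M_{N'}$ is torsion, and Corollary \ref{dich} applies.

\smallskip
\emph{Step 2. If $M_N/(\fa,\iota-1)M_N$ is torsion, the proposition holds for all $q=Np^a$.}

The tensor product of this module with $\Z_p[U/U_0(p^a)]$ is torsion. Apply \eqref{i1} and Corollary \ref{dich}.

\smallskip
\emph{Step 3. If the proposition holds for all divisors of $N$, then $M_N/\fa M_N$ is torsion.}

Otherwise let $N'\mid N$ be minimal such that $M_{N'}/\fa M_{N'}$ is not torsion. For some sign $s$, the module $X=M_{N'}/(\fa,w_{N'}-s)M_{N'}$ is not torsion. By Corollary \ref{dich},
\[
\sum_{k\le K,\ (-1)^\kappa=s}k\rk X(V_k)\gg K^3 .
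\]
The Eisenstein functionals contribute $O(K^2)$. So do the old forms: they come, with bounded multiplicity, from primitive forms of lower level with $\fa(f)=0$, and these are sparse by minimality.

The remaining functionals come from even forms of level $N'$ with $\fa(f)=0$, each counted at most twice. By \eqref{i2}, Step 1 and the hypothesis, these are sparse too. This is a contradiction.

\smallskip
\emph{Step 4. The proposition holds for $q=1$.}

This is contained in \cite{X}, but we give an independent argument. Take $N=1$ and $p=2$, and put
\[
X=M_1/(\iota-1)M_1=\Lambda\otimes_{\PGL_2(\Z)}\Delta .
\]
Let $U'\subset U_0(4)$ be the subgroup where the two diagonal entries are congruent modulo $4$. It is a pro-$2$ group with no element of trace zero, so it is torsion-free. Hence $\Z_2[[U']]$ is a domain \cite[Theorem C]{AB}.

We have $U=U'\PGL_2(\Z)$ and $U'\cap\PGL_2(\Z)=\Gamma_0(4)/\pm1$. So $X=\Z_2[[U']]\otimes_{\Gamma_0(4)}\Delta$. The ideal quadrilateral with vertices $\infty,-\frac12,0,\frac12$ is a fundamental domain for $\Gamma_0(4)$. Therefore $X$ is generated by $\xi_1=\{-\frac12,\infty\}$ and $\xi_2=\{-\frac12,0\}$, which satisfy
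\[
\big(\mat1101-1\big)\xi_1=\big(\mat1041-1\big)\xi_2 .
\]
Thus $X$ has rank at most one over $\Z_2[[U']]$, and one of $X/\fa X$ and $\fa X$ is torsion.

If $\fa X$ were torsion, the forms of level one with $\fa(f)\ne0$ would be sparse. By \eqref{i2} and Step 1, so would be those with $L(\half,f)\ne0$. But there are $\gg k$ of the latter for each large $k$ divisible by $4$ \cite{Lu}. So $X/\fa X$ is torsion, and Step 2 applies.

\smallskip
For $q>1$, write $q=Np^a$ with $p\nmid N$ and $a\ge1$. Steps 3 and 2 complete the proof by induction on $q$.\qed

\section{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}

Let $C\ge2$ be an admissible implied constant in Theorem \ref{main}. Given $Q$ and $Y$, call a pair $(N,p)$ \emph{exceptional} if
\[
\beta_p(N,K_0)>K_0Y/p
\]
for some power of two $K_0$ with $2\le K_0\le Q^2$. By Proposition \ref{height}, for each $N\le Q$,
\begin{equation}\label{exc}
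\sum_{p:\ (N,p)\text{ exceptional}}\frac1p
\le\sum_{K_0}\sum_p\frac{\beta_p(N,K_0)}{K_0Y}\ll\frac{(\log Q)^2}Y .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t2}]
Take $Y=(\log Q)^{5+2\log C}$, and let $\epsilon>0$. Choose $y$ large in terms of $\epsilon$, then $L$ large in terms of $y$ and $\epsilon$, and then $Q$ large. Apart from $O(\epsilon Q)$ exceptions, an integer $q\le Q$ has the following properties.
\begin{itemize}
\item[(i)] $q=q_0p_1\cdots p_r$, where $P^+(q_0)\le y<p_1<\dots<p_r$ and $q_0\le L$.
\item[(ii)] $1\le r\le2\log\log Q$ and $p_r\ge Q^{1/(4\log\log Q)}$.
\item[(iii)] $q$ is not divisible by $Np$ for any exceptional pair $(N,p)$.
\item[(iv)] $\sum_jC^j/p_j\le\epsilon$.
\end{itemize}
Property (i) is elementary, and (ii) follows from the Hardy--Ramanujan theorem. By \eqref{exc}, property (iii) fails for $O(Q(\log Q)^3/Y)$ integers. For (iv), the mean over $q\le Q$ of the sum is at most
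\[
\sum_{p>y}\frac C{p^2}\prod_{\ell<p}\Big(1+\frac C\ell\Big)\ll\sum_{p>y}\frac{(\log p)^C}{p^2}\ll y^{-1/2}.
\]

For such a $q$, put $N_j=q_0p_{j+1}\cdots p_r$, so that $N_r=q_0$ and $N_0=q$. Let $T_r$ be the least power of two with $T_r\ge Yp_r$. For $j=r,\dots,2$, let $T_{j-1}$ be the least power of two with $T_{j-1}\ge Y^2T_j$. For a suitable absolute constant $c$,
\[
Y^2T_1\le p_r\exp\big(c(\log\log Q)^2\big)\le Q^2 .
\]
Let $T_0=K$ be any number with $K\ge Y^2T_1$. By Theorem \ref{main} and (iii),
\[
\delta(N_{j-1},T_{j-1})\le C\Big(\delta(N_j,T_j)+\frac1{p_j}+\frac3Y\Big)\qquad(1\le j\le r).
\]
It follows that
\[
\delta(q,K)\le C^r\delta(q_0,T_r)+\sum_{j\le r}\frac{C^j}{p_j}+\frac{3rC^r}Y .
\]
We have $C^r\le(\log Q)^{2\log C}$, and Proposition \ref{fixed} gives $\delta(q_0,T_r)\ll_L1/p_r$. So the first and last terms tend to zero with $1/Q$, and $\delta(q,K)\le2\epsilon$.

Finally, $\nu(q)/\varphi(q)$ has bounded mean, so it exceeds $\epsilon^{-1/2}$ for only $O(\epsilon^{1/2}Q)$ integers $q\le Q$. Taking $\epsilon$ small in terms of $\varepsilon$ gives the theorem.
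\end{proof}

\begin{rem}
The order in which the primes are added matters. The error $1/p_j$ is multiplied by $C$ at each later step. When the largest primes come first, it is multiplied only by $C^j$, while $p_j$ typically grows doubly exponentially with $j$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{t1}]
For small $\theta>0$, only $O(\theta Q)+o(Q)$ integers $q\le Q$ have a prime factor exceeding $Q^{1-\theta}$. So the condition on $K$ in Theorem \ref{t2} holds for all but $o(Q)$ of them.

The levels to which that theorem applies contribute at most $\varepsilon K^2Q^2$ to the left side. The $O(\varepsilon Q)$ others contribute $O(\varepsilon^{1/2}K^2Q^2)$, by the bound $\delta\ll1$, Cauchy's inequality and $\sum_{q\le Q}\nu(q)^2\ll Q^3$.

For squarefree $q>1$ one has
\[
|\HH_k^+(q)|=\frac{k-1}{24}\,\varphi(q)+O\big((kq)^{5/6}\big)
\]
by \cite[Corollary 2.14]{ILS}. So the total number of even forms is $\gg K^2Q^2$. Since $\varepsilon$ is arbitrary, the theorem follows.
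\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
We use Theorem \ref{main} with $N=1$, where $\delta(1,K_0)\ll1/K_0$.

For the first bound we may assume $p\ge5$ and $K\ge p^2$, since it is trivial otherwise. Take $K_0=C_0\min(\sqrt K,p^2)$. Proposition \ref{height} gives $\beta_p(1,K_0)\ll K_0$. Hence
\[
\delta(p,K)\ll\frac1p+\frac p{K_0}+\frac{pK_0}K\ll\frac1p+\frac p{\sqrt K}.
\]

For the second bound take $Y=(\log Q)^4$. By \eqref{exc}, there are $O(Q/(\log Q)^2)$ primes $p\le Q$ such that $(1,p)$ is exceptional or $p\le\log Q$. For the others, let $K_0$ be the least power of two with $K_0\ge p\log Q$. Then
\[
\delta(p,K)\ll\frac1{\log Q}+\frac{p(\log Q)^5}K,
\]
which is $\ll1/\log Q$ when $K\ge p(\log Q)^6$.
\end{proof}

\end{document}
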